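# The Hasse principle for cubic hypersurfaces and the finiteness of Tate–Shafarevich groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a number field not containing a primitive cube root of unity, for example $\mathbb Q$. Assuming the finiteness of Tate–Shafarevich groups, we prove the Hasse principle for every smooth cubic hypersurface of dimension at least $3$ over $k$. We also prove it for every smooth cubic surface over $k$ whose 27 lines have Galois group $W(E_6)$ or its subgroup of index two. No other conjecture is used.

## 1. Introduction

Colliot-Thélène and Sansuc [CTSa] conjectured that the Brauer–Manin obstruction is the only obstruction to the Hasse principle on smooth cubic surfaces. For a cubic surface with large Galois action on its lines, and for every smooth cubic hypersurface of dimension at least $3$, there is no such obstruction, and the Hasse principle is expected to hold.

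Even the weaker statement for zero-cycles of degree one has been open. It is a basic case of Colliot-Thélène's conjecture on zero-cycles, recalled as Conjecture 0.1 in [Lia]. Fibration theorems such as those of Liang [Lia] and Harpaz–Wittenberg [HW] propagate that conjecture from the fibres to the total space, but they need it as an input for the fibres.

### Previous results

- Over $\mathbb Q$, the Hasse principle holds for nonsingular cubic forms in at least $10$ variables (Heath-Brown [HB]) and in $9$ variables (Hooley [Ho1]). It holds in $8$ variables under a Riemann hypothesis for Hasse–Weil $L$-functions [Ho2]. Over any number field it holds for nonsingular forms in at least $10$ variables (Browning–Vishe [BV]). For possibly singular forms in ten variables, see [BBGW].
- Swinnerton-Dyer [SD] proved it for *diagonal* cubic threefolds and for many *diagonal* cubic surfaces. He assumed that Tate–Shafarevich groups are finite and that $k$ contains no primitive cube root of unity.
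- Over $\mathbb Q$, it holds for a set of density one of cubic hypersurfaces in each dimension at least $3$ (Browning–Le Boudec–Sawin [BLS]) and of cubic surfaces (Browning–Zanoli [BZ]). These theorems do not apply to a prescribed equation.

Swinnerton-Dyer's method has since been extended to Kummer varieties and to intersections of two quadrics [HS, MS]; see [CTSk] for a recent account. To my knowledge, the Hasse principle for arbitrary nonsingular cubic forms in $5$, $6$ or $7$ variables was not known to follow from the finiteness of Tate–Shafarevich groups, even together with Schinzel's hypothesis.

### New results

Write $\omega$ for a primitive cube root of unity, $W=W(E_6)$, and $W^+\subset W$ for the simple subgroup of index $2$. For a number field $k$, consider the following special case of the Tate–Shafarevich conjecture.

> **(Fin$_k$)** For every quadratic extension $k'/k$ and every principally polarised abelian variety $A$ of dimension $5$ over $k'$, the group $\operatorname{Sha}(A)[3^\infty]$ is finite.

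**Theorem A.** *Let $k$ be a number field with $\omega\notin k$, and assume (Fin$_k$). Let $S$ be a smooth cubic surface over $k$ such that the Galois group of its 27 lines contains $W^+$. If $S(k_v)\neq\emptyset$ for every place $v$, then $S(k)\ne\emptyset$.*

The condition on the Galois group holds outside a thin set of cubic surfaces. Some condition is necessary, since the Hasse principle fails for special cubic surfaces. In higher dimension no such condition is needed.

**Theorem B.** *Let $k$ be a number field with $\omega\notin k$, and assume (Fin$_k$). Then every smooth cubic hypersurface $X\subset\mathbb P^n_k$ with $n\ge4$ satisfies the Hasse principle. The same holds for singular cubic hypersurfaces with $\dim\operatorname{Sing}X\le n-5$.*

Thus the finiteness of Tate–Shafarevich groups implies the Hasse principle for all nonsingular rational cubic forms in five or more variables. Both theorems come from an unconditional statement.

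**Theorem C.** *Let $k$ be a number field with $\omega\notin k$. Let $S$ be an everywhere locally soluble smooth cubic surface over $k$ such that the Galois group of its lines contains $W^+$. Then there are a quadratic extension $k'/k$, a principally polarised abelian fivefold $A$ over $k'$, and a class $\xi\in\operatorname{Sha}(A)[3]$ such that:*

1. *the $3$-Selmer group of $A$ has order $3$;*
2. *if $\xi=0$, then $S$ has a zero-cycle of degree $1$.*

To pass from zero-cycles to points we use the Cassels–Swinnerton-Dyer conjecture for surfaces. It was recently proved by Alexeev and Schreieder, building on work of Coray and Voisin.

> **[AS, Theorem 1.2].** A cubic surface over a field $k$ that has a point over a finite extension of degree prime to $3$ has a $k$-point.

This is used only in the last step of the proof of Theorem A. Without it, our proofs still give a zero-cycle of degree $1$ in Theorems A and B. Section 6 gives a consequence for fibrations over curves.

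### Method

Write $S=\{f=0\}$ and consider the cubic threefolds $T_c: cw^3=f(x)$ for $c\in k^*$. Their intermediate Jacobians $A_c$ are the cubic twists of the abelian fivefold that Allcock, Carlson and Toledo [ACT] attached to $S$. The Picard scheme of the surface of lines on $T_c$ has a distinguished component $P_c$, which is a torsor under $A_c$.

The main new observation is that a rational point on any $P_c$ gives a zero-cycle of degree $1$ on $S$. All the $P_c$ come from a single class in $H^1(k,V)$, where $V$ is the five-dimensional representation of $W$ over $\mathbb F_3$. We choose $c$ so that this class lies in a Selmer group of order $3$.

The use of a small Selmer group and the Cassels–Tate pairing to force a rational point is due to Swinnerton-Dyer, as is the auxiliary quadratic extension [SD]. We change Selmer groups one prime at a time, following Mazur–Rubin [MR] and Harpaz–Skorobogatov [HS].

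## 2. The group $W(E_6)$ modulo 3

The geometric Picard group of a smooth cubic surface is $\mathbb Zh\oplus\bigoplus_{i=1}^6\mathbb Ze_i$. Let $Q$ be the subgroup of classes of degree $0$. It is a negative definite root lattice of type $E_6$, and it is generated by differences of lines. Its Weyl group is $W$, and $W^+$ is the kernel of the determinant $\operatorname{sgn}:W\to\{\pm1\}$.

The lattice $Q$ has discriminant $3$. So the radical of the intersection form on $Q/3Q$ is a line, on which $W$ acts trivially. Put
$$V=(Q/3Q)/\text{radical}\cong\mathbb F_3^5 .$$
It is classical that $W^+$ is simple of order $25920$ and acts on $V$ as $\Omega_5(\mathbb F_3)$; see [Atl, p. 26]. In particular $V$ is an irreducible $W^+$-module. The reflection in a root $r$ acts on $V$ as a reflection, with $(-1)$-eigenspace spanned by the image of $r$.

**Lemma 2.1.** *Let $G\subset W\times\{\pm1\}$ be a subgroup containing $W^+\times\{1\}$. Suppose that the second projection $\varepsilon:G\to\{\pm1\}$ is nontrivial. Then*
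$$\dim H^1(G,V)\le1,\qquad H^1(G,V\otimes\varepsilon)=0 .$$

*Proof.* Number the simple reflections so that $s_1,\dots,s_5$ form a chain in the Dynkin diagram and $s_6$ is joined to $s_3$.

A cocycle $u:W\to V$ is determined by the six values $u(s_i)$, and $u(s_i)$ lies in the line $\ker(1+s_i)$. So the cocycles form a space of dimension at most $6$. The coboundaries form a space of dimension $5$. Hence $\dim H^1(W,V)\le1$.

Next put $U=V\otimes\operatorname{sgn}$. If $s,t$ are distinct commuting simple reflections, then $U^{\langle s,t\rangle}=0$. Indeed, $U^s$ is spanned by the root of $s$, and $t$ acts on this line of $U$ by $-1$. Suppose a cocycle $u:W\to U$ vanishes at $s$ and $t$, and $s'$ commutes with both. The cocycle identity shows that $u(s')$ is fixed by $s$ and $t$, so $u(s')=0$.

The group $\langle s_1,s_5\rangle$ has order $4$. After subtracting a coboundary we may therefore assume $u(s_1)=u(s_5)=0$. The preceding remark gives $u(s_3)=u(s_6)=0$. The pair $s_5,s_6$ then gives $u(s_2)=0$, and the pair $s_1,s_6$ gives $u(s_4)=0$. Thus $H^1(W,U)=0$.

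By Shapiro's lemma, restriction $H^1(W,V)\to H^1(W^+,V)$ is an isomorphism. So $H^1(W^+,V)$ has dimension at most $1$, and $G$ acts trivially on it. Since $G/W^+$ is a $2$-group,
$$H^1(G,V)=H^1(W^+,V),\qquad H^1(G,V\otimes\varepsilon)=\bigl(H^1(W^+,V)\otimes\varepsilon\bigr)^G=0.\qquad\square$$

For $g\in W$, let $d_\pm(g)$ be the dimension of the $(\pm1)$-eigenspace of $g$ on $V$.

**Lemma 2.2.** *There is an element $g\in W^+$ of order $5$ with $d_+(g)=1$. Each of the two cosets of $W^+$ in $W$ contains an element of $2$-power order with $d_--d_+=1$, and one with $d_--d_+=-1$.*

*Proof.* Let $\mathfrak S_6\subset W$ permute the $e_i$. The character $\operatorname{sgn}$ restricts to the usual sign. The Picard group modulo $3$ has a filtration with quotients $\mathbb F_3,V,\mathbb F_3$. So if $g\in\mathfrak S_6$ has order prime to $3$, then $V\oplus\mathbb F_3$ is isomorphic, as a $\langle g\rangle$-module, to the permutation module $\mathbb F_3^6$.

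Hence $d_+(g)+1$ is the number of cycles of $g$, and $d_-(g)$ is the number of cycles of even length. For the first assertion take $(12345)$. For the second use the following elements.

| | $d_--d_+=1$ | $d_--d_+=-1$ |
|---|---|---|
| even | $(1234)(56)$ | $(12)(34)$ |
| odd | $(12)(34)(56)$ | $(1234)$ |

$\square$

## 3. Geometry

In this section $k$ is any field of characteristic $0$, and $G_k=\operatorname{Gal}(\bar k/k)$.

### 3.1. The surface of lines on a cubic threefold

Let $T\subset\mathbb P^4_k$ be a smooth cubic threefold and let $F$ be its variety of lines. Let $p:\mathbb L\to F$ and $q:\mathbb L\to T$ be the projections from the universal line. For a $1$-cycle $Z$ on $T_{\bar k}$ put
$$C_Z=p_*q^*Z\in\operatorname{Pic}F_{\bar k}.$$
For a line $\ell$, this is the class of the curve of lines meeting $\ell$. Put $A=\operatorname{Pic}^0_{F/k}$.

We use three classical facts. The first two are in Clemens–Griffiths [CG] and the third is in Beauville [Bea]; see also [Huy, Chapter 5].

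- **(F1)** $F$ is a smooth, projective, geometrically connected surface, with $\chi(\mathcal O_F)=6$ and $\dim A=5$. For every line $\ell$ one has $C_\ell^2=5$, and $K_F$ is numerically equivalent to $3C_\ell$.
- **(F2)** Over $\mathbb C$, the map $p_*q^*:H^3(T,\mathbb Q)\to H^1(F,\mathbb Q)$ is an isomorphism. The homomorphism $\operatorname{Alb}_F=A^\vee\to A$ induced by $\ell\mapsto C_\ell$ is an isomorphism, and up to sign it is a principal polarisation.
- **(F3)** The Albanese map of $F_{\bar k}$ is injective. By (F2), distinct lines therefore have distinct classes $C_\ell$.

The incidence correspondence is defined over $k$. So $A$ has a principal polarisation defined over $k$, and it is preserved by isomorphisms of cubic threefolds.

Let $P$ be the component of $\operatorname{Pic}_{F/k}$ that receives the $k$-morphism $F\to\operatorname{Pic}_{F/k}$, $\ell\mapsto C_\ell$. Since $F$ is geometrically connected, $P$ is a torsor under $A$.

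**Proposition 3.1.** *If $P(k)\ne\emptyset$, then every hyperplane section of $T$ defined over $k$ has a point over an extension of $k$ of degree prime to $3$.*

*Proof.* Represent a point of $P(k)$ by a line bundle $\mathcal L$ on $F_L$, where $L/k$ is finite and Galois. By Riemann–Roch and (F1),
$$\chi(\mathcal L)=6+\tfrac12(5-15)=1 .$$

We first show that $\mathcal L$ descends to $F$. Its class is Galois invariant. So for each $g\in\operatorname{Gal}(L/k)$ we can choose a semilinear automorphism $u_g$ of $\mathcal L$ lying over $g$. Then $u_gu_h=\beta(g,h)u_{gh}$ for a $2$-cocycle $\beta$ with values in $L^*$.

The $u_g$ act semilinearly on the one-dimensional $L$-vector space
$$\bigotimes_i\bigl(\det H^i(F_L,\mathcal L)\bigr)^{\otimes(-1)^i},$$
with cocycle $\beta^{\chi(\mathcal L)}=\beta$. Choosing a basis of this space exhibits $\beta$ as a coboundary. So after rescaling, the $u_g$ form a descent datum.

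We obtain a line bundle on $F$ whose self-intersection is a zero-cycle of degree $5$. Hence $F$ has a closed point of degree prime to $3$. That is, $T$ contains a line defined over an extension $k_1/k$ of degree prime to $3$. This line has a $k_1$-point on every hyperplane defined over $k$. $\square$

### 3.2. Cyclic cubic threefolds

Let $S=\{f=0\}\subset\mathbb P^3_k$ be a smooth cubic surface. For $c\in k^*$ let
$$T_c:\quad cw^3=f(x_0,x_1,x_2,x_3).$$
This is a smooth cubic threefold, and $S$ is its hyperplane section $w=0$. Write $F_c$, $A_c$, $P_c$ for the objects of §3.1 attached to $T_c$, and put $A=A_1$.

**Lemma 3.2.** *If $S(k)\neq\emptyset$, there are an extension $k_1/k$ of degree at most $2$ and an element $c\in k_1^*$ such that $P_c(k_1)\ne\emptyset$.*

*Proof.* Let $t$ be the symmetric trilinear form with $t(x,x,x)=f(x)$, and let $x\in k^4$ be a nontrivial zero of $f$. Consider the equations $t(x,x,y)=t(x,y,y)=0$ for $y$ in a three-dimensional complement to $kx$. One is linear and one is quadratic, so they have a nonzero solution $y$ over an extension $k_1$ of degree at most $2$.

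Then $f(ax+by)=b^3f(y)$. If $c=f(y)\ne0$, the points $(ax+by,\,b)$ form a $k_1$-line on $T_c$. If $f(y)=0$, then $S\subset T_1$ contains a $k_1$-line. In either case the line $\ell$ gives the required point $C_\ell$. $\square$

The group scheme $\mu_3$ acts on $T_c$ by multiplying $w$, and it fixes $S$ pointwise. It therefore acts on $F_c$, and by push-forward on $A_c$, preserving the polarisation. Write $[\zeta]$ for the automorphism given by $\zeta\in\mu_3$.

Since $T_c/\mu_3=\mathbb P^3$, there are no nonzero $\mu_3$-invariants in $H^3(T_c,\mathbb Q)$. By (F2), $1+[\omega]+[\omega]^2=0$ on $A_c$. Put $\theta=[\omega]-[\omega]^{-1}$. Then
$$\theta^2=-3,\qquad \ker\theta=A_c^{\mu_3},\qquad g\theta g^{-1}=\varepsilon(g)\theta\quad(g\in G_k),\tag{1}$$
where $\varepsilon:G_k\to\{\pm1\}$ is the character giving the action on $\mu_3$. In particular $A_c^{\mu_3}$ is killed by $3$ and has order $3^5$.

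Choose $\gamma\in\bar k$ with $\gamma^3=c$, and put $\chi_c(g)=g(\gamma)/\gamma\in\mu_3$. The map $(x,w)\mapsto(x,\gamma w)$ is an isomorphism $T_c\to T_1$ over $\bar k$. It commutes with $\mu_3$ and is the identity on $S$. It identifies $A_c(\bar k)$ with $A(\bar k)$, and the Galois action on $A_c(\bar k)$ becomes
$$a\longmapsto[\chi_c(g)]^{-1}g(a).\tag{2}$$

Let $K$ be the field of definition of the 27 lines of $S$, and let $\Gamma=\operatorname{Gal}(K/k)\subset W$. Through $\Gamma$, the module $V$ of Section 2 is a $G_k$-module.

**Proposition 3.3.** *Assume $\Gamma\supset W^+$.*

1. *There is an isomorphism of Galois modules $A^{\mu_3}\cong V$. Through (2) it gives an identification $A_c^{\mu_3}=V$ for every $c$.*
2. *Put $A'_c=A_c/V$. Then $(A'_c)^{\mu_3}=A_c[3]/V$. Through (2), this Galois module is independent of $c$. We call it $V'$. One has $V'\cong V\otimes\varepsilon$.*
3. *The Weil pairing induces a perfect pairing $V\times V'\to\mu_3$, independent of $c$.*
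4. *There is a class $\alpha\in H^1(\Gamma,V)\subset H^1(k,V)$ whose image in $H^1(k,A_c)$ is the class of $P_c$, for every $c$.*

Over $\mathbb C$, the identification in (1) is due to Allcock, Carlson and Toledo [ACT].

*Proof.* (1) Regard a divisor on $S_{\bar k}$ as a $1$-cycle on $T_1$. Then $D\mapsto C_D$ is a Galois equivariant homomorphism $\operatorname{Pic}S_{\bar k}\to\operatorname{Pic}(F_1)_{\bar k}$. Its image is fixed by $\mu_3$, and it sends differences of lines into $A(\bar k)$. So it induces a map $Q/3Q\to A^{\mu_3}$.

By (F3), the image of this map has at least $27$ elements. The composition factors of the Galois module $Q/3Q$ are $\mathbb F_3$ and $V$, so $V$ is a composition factor of the image. As $A^{\mu_3}$ has order $3^5$, it is isomorphic to $V$. The action (2) agrees with the untwisted action on $\mu_3$-invariants.

(2) The class of $a$ in $A_c/V$ is fixed by $\mu_3$ if and only if $\theta a\in V$. By (1) this means $3a=0$. Since $\mu_3$ acts trivially on $A_c[3]/V$, the action (2) on this group does not depend on $c$. The map $\theta$ induces a bijection $A_c[3]/V\to V$. By the last identity in (1), this is an isomorphism onto $V\otimes\varepsilon$.

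(3) The Weil pairing on $A_c[3]$ is $\mu_3$-invariant, so the adjoint of $\theta$ is $-\theta$. The annihilator of $V=\theta A_c[3]$ is therefore $\ker\theta=V$. The pairing is independent of $c$ because the isomorphism $T_c\to T_1$ preserves the polarisations.

(4) Fix a line $\ell\subset S_{\bar k}$. Then $C_\ell\in P_c(\bar k)$, so the class of $P_c$ is represented by the cocycle $g\mapsto C_{g\ell}-C_\ell$. This cocycle takes values in $V$, factors through $\Gamma$, and does not depend on $c$. $\square$

The identifications in the proposition do not depend on the choice of $\gamma$, because $\mu_3$ acts trivially on $V$ and $V'$.

## 4. Selmer groups

In this section $k$ is a number field with $\omega\notin k$, and $S$ is a smooth cubic surface with $\Gamma\supset W^+$. We keep the notation of §3.2. Put
$$E=K(\omega),\qquad G=\operatorname{Gal}(E/k)\subset W\times\{\pm1\}.$$
The second projection is $\varepsilon$, which is nontrivial. The commutator subgroup of $G$ is $W^+\times\{1\}$. So Lemma 2.1 applies to $G$, and $G$ has no quotient of order $3$.

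Fix a finite set $\Sigma_0$ of places of $k$ containing the archimedean places, the places above $3$, the places ramified in $E$, and the places of bad reduction of $A$.

### 4.1. Local conditions

Let $\phi:A_c\to A'_c$ be the quotient map, and let $\phi':A'_c\to A_c$ be the isogeny with $\phi'\phi=3$. Their kernels are $V$ and $V'$. For a place $v$ and $c\in k_v^*$, define
$$L_v(c)=\ker\bigl(H^1(k_v,V)\to H^1(k_v,A_c)\bigr),\qquad L'_v(c)=\ker\bigl(H^1(k_v,V')\to H^1(k_v,A'_c)\bigr).$$
The connecting maps identify these groups with $A'_c(k_v)/\phi A_c(k_v)$ and $A_c(k_v)/\phi'A'_c(k_v)$. By Proposition 3.3(4),
$$P_c(k_v)\ne\emptyset\iff\alpha_v\in L_v(c).\tag{3}$$

**Lemma 4.1.**

1. *$L_v(c)$ and $L'_v(c)$ depend only on the class of $c$ in $k_v^*/k_v^{*3}$.*
2. *They are exact annihilators of each other under the local Tate pairing.*
3. *If $v\notin\Sigma_0$ and $3\mid v(c)$, they are the unramified subgroups $H^1_{\rm ur}(k_v,V)$ and $H^1_{\rm ur}(k_v,V')$.*
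4. *If $v\notin\Sigma_0$ and $3\nmid v(c)$, neither contains a nonzero unramified class, and $\dim L_v(c)=\dim H^0(k_v,V')$.*

*Proof.* (1) If $c'=cu^3$ with $u\in k_v^*$, then $w\mapsto uw$ is a $k_v$-isomorphism $T_{c'}\to T_c$. It is compatible with our identifications of $V$ and $V'$.

(2) Let $\mathcal K\subset H^1(k_v,A_c[3])$ be the image of $A_c(k_v)$. By Tate's local duality [Mil, I.3.4], $\mathcal K$ is its own annihilator. (At archimedean places all these groups vanish.) Now $L_v(c)$ is the inverse image of $\mathcal K$ in $H^1(k_v,V)$, and $L'_v(c)$ is the image of $\mathcal K$ in $H^1(k_v,V')$. The maps $V\to A_c[3]$ and $A_c[3]\to V'$ are dual to each other, which gives the claim.

(3) The cocycle $\chi_c$ is trivial on the inertia group $I_v$. By (2) of §3.2 and the Néron–Ogg–Shafarevich criterion, $A_c$ has good reduction. The claim is then the standard description of the local condition for an isogeny of degree prime to $v$ at a place of good reduction.

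(4) The group $I_v$ acts trivially on $A[3^\infty]$ and on $A'_1[3^\infty]$, and $\chi_c:I_v\to\mu_3$ is surjective. The twisted action therefore satisfies
$$A_c[3^\infty]^{I_v}=V,\qquad A'_c[3^\infty]^{I_v}=V'.\tag{4}$$
As $v\nmid3$, each of $A_c(k_v)$ and $A'_c(k_v)$ is the product of a finite $3$-group and a uniquely $3$-divisible group. By (4), these finite $3$-groups are $H^0(k_v,V)$ and $H^0(k_v,V')$. The isogeny $\phi$ kills the first of them and is bijective on the uniquely $3$-divisible parts. So the connecting map is an isomorphism $H^0(k_v,V')\to L_v(c)$.

Let $x\in H^0(k_v,V')$ be nonzero. Its image is unramified only if some point of $\phi^{-1}(x)$ is fixed by $I_v$. But $\phi^{-1}(x)\subset A_c[3]\setminus V$, so (4) rules this out. The same argument with $\phi'$ applies to $L'_v(c)$. $\square$

For $c\in k^*$, let $\operatorname{Sel}_c\subset H^1(k,V)$ and $\operatorname{Sel}'_c\subset H^1(k,V')$ be the finite groups defined by the local conditions $L_v(c)$ and $L'_v(c)$. Put
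$$\delta(c)=\dim\operatorname{Sel}_c-\dim\operatorname{Sel}'_c .$$
We have $H^0(k,V)=H^0(k,V')=0$. So Lemma 4.1(2),(3) and the Greenberg–Wiles formula [NSW, Theorem 8.7.9] give
$$\delta(c)=\sum_v\bigl(\dim L_v(c)-\dim H^0(k_v,V)\bigr).\tag{5}$$
The term at $v$ is zero in the situation of Lemma 4.1(3).

Call $c\in k^*$ **admissible** if $\alpha\in\operatorname{Sel}_c$. By (3), this means that $P_c$ is everywhere locally soluble. The class $\alpha$ is inflated from $\Gamma$, so it has two properties that we use repeatedly:

- it is unramified outside $\Sigma_0$;
- it vanishes at every $v\notin\Sigma_0$ whose Frobenius in $G$ has order prime to $3$.

### 4.2. Choosing the twist

For a finite set of places $\Sigma\supset\Sigma_0$, let $M_\Sigma/k$ be the class field of the open subgroup of finite index
$$H_\Sigma=k^*\cdot(\mathbb A_k^*)^3\cdot\prod_{v\notin\Sigma}\mathcal O_v^*\ \subset\ \mathbb A_k^* .$$
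It is abelian of exponent dividing $3$ and unramified outside $\Sigma$. Since $G$ has no quotient of order $3$,
$$\operatorname{Gal}(EM_\Sigma/k)=G\times\operatorname{Gal}(M_\Sigma/k).\tag{6}$$

**Lemma 4.2.** *Let $c_v\in k_v^*$ for $v\in\Sigma$. Let $\tau\in\operatorname{Gal}(M_\Sigma/k)$ be the inverse of the Artin symbol of the idele $(c_v)_{v\in\Sigma}$. Let $\mathfrak p\notin\Sigma$ be a prime with Frobenius $\tau$. Then there is $d\in k^*$ such that*

- *$d/c_v\in k_v^{*3}$ for $v\in\Sigma$;*
- *$v_{\mathfrak p}(d)\equiv1\pmod 3$;*
- *$v(d)\equiv0\pmod3$ for all other $v$.*

*Proof.* Take the idele with components $c_v$ at $v\in\Sigma$, a uniformiser at $\mathfrak p$, and $1$ elsewhere. Its Artin symbol is trivial, so it lies in $H_\Sigma$. Write it as a product according to the definition of $H_\Sigma$, and let $d$ be the factor in $k^*$. $\square$

**Proposition 4.3.** *Suppose that for each $v\in\Sigma_0$ there is $c_v\in k_v^*$ with $P_{c_v}(k_v)\ne\emptyset$. Then there is an admissible $c\in k^*$ with*
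$$\dim\operatorname{Sel}_c=1,\qquad\operatorname{Sel}'_c=0 .$$

*Proof.* **Step 1: an admissible $c$ exists.** Take $\Sigma=\Sigma_0$ and the given $c_v$ in Lemma 4.2. By (6) and Chebotarev's theorem, there is a prime $\mathfrak p\notin\Sigma_0$ with Frobenius $(1,\tau)$. Let $c$ be the element given by the lemma.

Then $\alpha_v\in L_v(c)$ at every place. For $v\in\Sigma_0$ this follows from (3) and Lemma 4.1(1). At $\mathfrak p$ we have $\alpha_{\mathfrak p}=0$. At the other places it follows from Lemma 4.1(3).

**Step 2: modification at one prime.** Let $c$ be admissible, and put
$$\Sigma=\Sigma_0\cup\{v:3\nmid v(c)\},\qquad M=M_\Sigma .$$
Let $\sigma\in G$ have order prime to $3$. Let $\mathfrak p\notin\Sigma$ be any prime whose Frobenius in (6) is conjugate to $(\sigma,1)$; such primes exist by Chebotarev's theorem. Apply Lemma 4.2 with all $c_v=1$ to obtain $d$, and put $c'=cd$.

By Lemma 4.1(1),(3), the local conditions for $c$ and $c'$ agree at every place other than $\mathfrak p$. At $\mathfrak p$ they change from those of Lemma 4.1(3) to those of Lemma 4.1(4). Since $\alpha_{\mathfrak p}=0$, the element $c'$ is admissible. By (5),
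$$\delta(c')=\delta(c)+\dim (V')^{\sigma}-\dim V^{\sigma}.\tag{7}$$

**Step 3: we can arrange $\delta(c)=1$.** As $\varepsilon\neq1$, the group $G$ contains $Y\times\{-1\}$ for some coset $Y$ of $W^+$ in $W$. For $\sigma=(g,-1)$ with $g\in Y$ of $2$-power order, formula (7) reads
$$\delta(c')=\delta(c)+d_-(g)-d_+(g).$$
By Lemma 2.2 we can raise or lower $\delta$ by $1$. After finitely many such modifications, $c$ is admissible and $\delta(c)=1$.

**Step 4: we can make $\operatorname{Sel}'_c$ vanish.** Among the admissible $c$ with $\delta(c)=1$, choose one for which $\dim\operatorname{Sel}'_c$ is minimal. Suppose that $\operatorname{Sel}'_c\ne0$. Then $\dim\operatorname{Sel}_c\ge2$.

By Lemma 2.1 and the inflation–restriction sequence, there are classes $b\in\operatorname{Sel}_c$ and $b'\in\operatorname{Sel}'_c$ whose restrictions to $G_E$ are nonzero. Represent them by cocycles, denoted by the same letters. Their restrictions to $G_E$ are $G_k$-equivariant homomorphisms to the irreducible modules $V$ and $V'$, so they are surjective.

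Take $\Sigma$ and $M$ as in Step 2, and put $N=G_{EM}$. The image $b(N)$ is a submodule of $V$. If it were zero, $V$ would be a quotient of $\operatorname{Gal}(EM/E)$, on which $G_k$ acts trivially by conjugation. Hence $b(N)=V$. In the same way $b'(N)=V'$.

Let $g\in W^+$ be the element of order $5$ from Lemma 2.2, and put $\sigma=(g,1)$. Both $V/(\sigma-1)V$ and $V'/(\sigma-1)V'$ have dimension $1$. Choose $x_0\in G_k$ with image $(\sigma,1)$ in (6). For $n\in N$ we have $b(nx_0)=b(n)+b(x_0)$, and likewise for $b'$. Therefore each of the sets
$$\{n\in N:b(nx_0)\in(\sigma-1)V\},\qquad\{n\in N:b'(nx_0)\in(\sigma-1)V'\}$$
is a coset of a subgroup of index $3$ in $N$. Two such cosets do not cover $N$. Choose $n$ outside both.

Take a finite Galois extension of $k$ containing $EM$, through whose Galois group both cocycles factor. By Chebotarev's theorem there is a prime $\mathfrak p\notin\Sigma$, unramified in this extension, with Frobenius conjugate to the image of $nx_0$. Evaluation at Frobenius identifies unramified cohomology with coinvariants. So $b_{\mathfrak p}$ spans the line $H^1_{\rm ur}(k_{\mathfrak p},V)$, and $b'_{\mathfrak p}\ne0$.

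Modify $c$ at $\mathfrak p$ as in Step 2. The new element $c'$ is admissible, and $\delta(c')=1$ by (7).

Let $a'\in\operatorname{Sel}'_{c'}$. For $v\ne\mathfrak p$, the classes $b_v$ and $a'_v$ are orthogonal by Lemma 4.1(2). The local invariants of $b\cup a'\in\operatorname{Br}k$ sum to zero, so $b_{\mathfrak p}$ and $a'_{\mathfrak p}$ are orthogonal too. Thus $a'_{\mathfrak p}$ annihilates $H^1_{\rm ur}(k_{\mathfrak p},V)$, which means that it is unramified [Mil, I.2.6]. By Lemma 4.1(4), $a'_{\mathfrak p}=0$. This proves that
$$\operatorname{Sel}'_{c'}\subset\{a'\in\operatorname{Sel}'_c:a'_{\mathfrak p}=0\}.$$
The right side does not contain $b'$, contradicting minimality.

Hence $\operatorname{Sel}'_c=0$, and $\dim\operatorname{Sel}_c=\delta(c)=1$. $\square$

## 5. Cubic surfaces

**Proof of Theorem C.** Take $E$ and $\Sigma_0$ as in Section 4. For each $v\in\Sigma_0$, apply Lemma 3.2 over $k_v$. It gives $a_v\in k_v^*$ such that some $P_c$, with $c\in k_v(\sqrt{a_v})^*$, has a point over $k_v(\sqrt{a_v})$.

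By weak approximation, choose $a\in k^*$ with $a/a_v\in k_v^{*2}$ for all $v\in\Sigma_0$, and with odd valuation at some place outside $\Sigma_0$. Put $k'=k(\sqrt a)$. This extension ramifies at a place where $E$ does not, so $k'\cap E=k$. Hence $\omega\notin k'$, and the Galois group of the lines over $k'$ is still $\Gamma$.

The hypothesis of Proposition 4.3 holds over $k'$ for the set of places above $\Sigma_0$. Let $c\in k'^*$ be given by that proposition. The abelian variety in the theorem will be $A_c$, and $\xi$ will be the class of $P_c$. This class is the image of $\alpha\in\operatorname{Sel}_c$, so it lies in $\operatorname{Sha}(A_c)[3]$.

Since $H^0(k',V')=0$, there is an exact sequence
$$0\to H^1(k',V)\to H^1(k',A_c[3])\to H^1(k',V').$$
It restricts to an exact sequence
$$0\to\operatorname{Sel}_c\to\operatorname{Sel}_3(A_c)\to\operatorname{Sel}'_c=0.$$
So $\operatorname{Sel}_3(A_c)$ has order $3$.

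If $\xi=0$, then $P_c(k')\ne\emptyset$. By Proposition 3.1, $S$ has a point over an extension of $k'$ of degree prime to $3$. That extension also has degree prime to $3$ over $k$. A line section of $S$ is a zero-cycle of degree $3$, so $S$ has a zero-cycle of degree $1$. $\square$

**Proof of Theorem A.** Let $k'$, $A$ and $\xi$ be as in Theorem C. The group $\operatorname{Sha}(A)[3]$ is a quotient of $\operatorname{Sel}_3(A)$, so it has dimension at most $1$ over $\mathbb F_3$.

By (Fin$_k$), the group $\operatorname{Sha}(A)[3^\infty]$ is finite. The Cassels–Tate pairing attached to the principal polarisation is then nondegenerate on it [Mil, I.6.13]. The pairing is antisymmetric [Fla], hence alternating on a group of odd order. So $\dim\operatorname{Sha}(A)[3]$ is even, and it must be $0$.

Thus $\xi=0$, and $S$ has a zero-cycle of degree $1$. By [AS, Theorem 1.2], $S(k)\ne\emptyset$. $\square$

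Unconditionally, the argument shows that a counterexample to the Hasse principle among these surfaces would produce an abelian fivefold with $\operatorname{Sha}[3^\infty]\cong\mathbb Q_3/\mathbb Z_3$.

## 6. Higher dimensions and fibrations

**Proof of Theorem B.** Assume that $X(k_v)\ne\emptyset$ for all $v$. We use the classical method of linear sections to find a surface in $X$ to which Theorem A applies.

The bound on the singular locus implies that $X$ is geometrically integral. If $X_{\bar k}$ is a cone, its vertex is a linear space defined over $k$, and $X(k)\ne\emptyset$. So assume it is not a cone.

Then $X(k_v)$ is Zariski dense in $X$ for every $v$. If $X$ has a smooth $k_v$-point, this follows from the implicit function theorem. A singular $k_v$-point has multiplicity $2$, and projection from it shows that $X$ is rational over $k_v$.

By Bertini's theorem, a general $4$-plane $\Lambda\subset\mathbb P^n_k$ cuts out a smooth cubic threefold $X_0$. A general plane $\Pi\subset\Lambda$ defined over $k$ is the axis of a Lefschetz pencil of hyperplane sections of $X_0$, and $X\cap\Pi$ is a smooth plane cubic. This cubic has $k_v$-points for all $v$ outside a finite set $\Sigma$, by the Hasse bound and Hensel's lemma.

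Let $B\cong\mathbb P^{n-3}_k$ parametrise the $3$-planes containing $\Pi$. For $t\in B$ let $S_t$ be the corresponding section of $X$. Let $B^\circ\subset B$ be the nonempty open set where $S_t$ is a smooth surface.

*The geometric monodromy group of the 27 lines over $B^\circ$ is $W$.* It suffices to check this for the Lefschetz pencil, after embedding $k$ in $\mathbb C$. By Picard–Lefschetz theory [Voi, Chapters 2–3], the vanishing cycles are roots of $Q$ and span $Q\otimes\mathbb Q$. The monodromy group is generated by the reflections in them, and they are conjugate up to sign under this group.

The monodromy group is therefore the Weyl group of an irreducible root subsystem of rank $6$ in $E_6$. Such a subsystem has type $A_6$, $D_6$ or $E_6$, with discriminant $7$, $4$ or $3$. A sublattice of finite index in $Q$ has discriminant $3$ times a square. So the subsystem is all of $E_6$.

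*Choice of a section.* For $v\in\Sigma$, let $U_v$ be the set of $t\in B^\circ(k_v)$ with $S_t(k_v)\ne\emptyset$. It is open, by the implicit function theorem. It is nonempty, because $X(k_v)$ is Zariski dense and the projection $X\setminus\Pi\to B$ is dominant.

Hilbert's irreducibility theorem is compatible with weak approximation [Eke]. So there is $t\in B^\circ(k)$ that lies in $U_v$ for all $v\in\Sigma$ and for which the lines of $S_t$ have Galois group $W$. The surface $S_t$ has $k_v$-points for $v\in\Sigma$ by construction. It has them for $v\notin\Sigma$ because it contains $X\cap\Pi$. Theorem A gives a $k$-point on $S_t\subset X$. $\square$

We finish with the consequences for zero-cycles.

**Corollary 6.1.** *Let $k$ be a number field with $\omega\notin k$. Assume that Tate–Shafarevich groups of abelian varieties over number fields are finite.*

1. *Let $X$ be a cubic surface as in Theorem A or a cubic hypersurface as in Theorem B. If $X$ has a zero-cycle of degree $1$ over every $k_v$, then $X(k)\ne\emptyset$.*
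2. *Let $\pi:X\to C$ be a surjective morphism of smooth, projective, geometrically integral $k$-varieties, where $C$ is a curve and all fibres are geometrically integral. Suppose that the generic fibre is a smooth cubic hypersurface of dimension at least $3$, or a smooth cubic surface whose lines have Galois group over $k(C)$ containing $W^+$. Then the Brauer–Manin obstruction attached to $\pi^*\operatorname{Br}C$ is the only obstruction to the existence of a zero-cycle of degree $1$ on $X$.*

*Proof.* (1) Over a local field, a cubic hypersurface with a zero-cycle of degree $1$ has a rational point [Cor]. Apply Theorem A or B.

(2) Adjoin $\omega$ to $k(C)$, and in the surface case also adjoin the fields of definition of the 27 lines. The resulting Galois extension defines a connected finite étale cover $Z\to U$ of a dense open set $U\subset C$. Shrink $U$ so that $\pi$ is a family of smooth cubics over it.

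The closed points $x\in U$ over which the fibre of $Z$ is connected form a generalised Hilbertian subset in the sense of [Lia, Définition 1.2]. Specialisation at such a point preserves the Galois group of the cover. So $\omega\notin k(x)$, and the fibre $X_x$ satisfies the Hasse principle by Theorem A or B over $k(x)$.

Liang's theorem [Lia, Théorème 2.1] gives the stated conclusion whenever all fibres are geometrically integral, $\operatorname{Sha}(\operatorname{Jac}C)$ is finite, and the fibres over a generalised Hilbertian subset satisfy the Hasse principle. $\square$

## 7. What remains open

Theorems A and B are conditional on (Fin$_k$), and they do not address weak approximation. Two further cases are not covered.

If $\omega\in k$, then $V'\cong V$, and formula (7) no longer lets us change $\delta$. The same restriction on the field occurs in [SD].

If $\Gamma$ does not contain $W^+$, then $V$ may be reducible and a Brauer–Manin obstruction may occur. Proposition 3.1 still applies to such surfaces, but the Selmer group argument of Section 4 does not.
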